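\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\nr}[1]{\left\Vert #1\right\Vert}
\newcommand{\innp}[2]{\left\langle #1,#2\right\rangle}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\stepp}{\smallskip\noindent$\bullet$\quad}
\DeclareMathOperator{\Span}{span}

\title[A waveguide with sparse boundary damping]{Exponential decay for the Schr\"odinger equation on a waveguide with sparse boundary damping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that small scattered patches of boundary absorption are enough for exponential decay of the Schr\"odinger equation on a straight waveguide, in every dimension. For an arbitrary width, it suffices that the absorption index dominates a non-zero almost periodic function on one side. Without any periodicity, a uniformly continuous index gives exponential decay on all sufficiently thin guides if and only if it is thick. Along the way we prove that the free Schr\"odinger equation is observable in any time from every uniformly continuous thick function.
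\end{abstract}

\maketitle

\section{Introduction}

Fix $d\geq 2$ and $l>0$, and set $m=d-1$ and $\Omega=\R^m\times\left]0,l\right[$. Given a non-negative absorption index $a\in L^\infty(\partial\Omega)$, we study the problem
\begin{equation}\label{schro}
\begin{cases}
i\partial_t u+\Delta u=0 & \text{on } \left]0,+\infty\right[\times\Omega,\\
\partial_\nu u=iau & \text{on } \left]0,+\infty\right[\times\partial\Omega,\\
u(0,\cdot)=u_0 & \text{on } \Omega.
\end{cases}
\end{equation}
The mass $\nr{u(t)}_{L^2(\Omega)}^2$ decreases at the rate $2\int_{\partial\Omega}a|u(t)|^2$. We call \eqref{schro} \emph{exponentially stable} if there are $\gamma>0$ and $C\geq0$ such that
\[
\forall u_0\in L^2(\Omega),\ \forall t\geq0,\qquad \nr{u(t)}_{L^2(\Omega)}\leq Ce^{-\gamma t}\nr{u_0}_{L^2(\Omega)}.
\]

Royer \cite{Royer} proved exponential stability when $a$ is Lipschitz and bounded below by a positive constant on the whole boundary, or on one entire side if it vanishes on the other. See \cite{ABR} for a system of two equations. In this situation only the rays parallel to the boundary escape the damping. We know of no result for \eqref{schro} in which both sides have undamped parts, and our purpose is to find how much of the damping can be removed.

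\medskip

On compact domains it is well known that the Schr\"odinger equation may need much less than geometric control. A flat torus is observed from any non-empty open set \cite{Jaffard,Komornik,AM}; see \cite{BZ} for rougher sets. For observation at the boundary, Tenenbaum and Tucsnak \cite{TT}, extending \cite{RTTT}, showed that a two-dimensional rectangle with Neumann conditions is observed from any non-empty open subset of its boundary. Their proof combines non-harmonic Fourier series with a count of lattice points near ellipses.

On the Euclidean space the relevant notion is thickness. A function $b\geq0$ on $\R^m$ is \emph{thick} if
\[
\inf_{x\in\R^m}\int_{B(x,L)}b>0\qquad\text{for some } L>0.
\]
Thickness is necessary for observability of the free equation, and it is sufficient when $m=1$ \cite{HWW,MPS}. For $m\geq2$ the known sufficient conditions require more, for instance periodicity \cite{Wunsch,Taufer}, the comb geometric control condition of Green and Kleinhenz \cite{GK}, or radial symmetry \cite{WX}. Whether every bounded, uniformly continuous thick function gives observability is Question 1 in \cite{GK}.

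\medskip

We write $a^0=a(\cdot,0)$ and $a^1=a(\cdot,l)$. By an almost periodic function we mean a uniform limit of finite sums $\sum c_\xi e^{i\xi\cdot x}$, $\xi\in\R^m$. Our first main result holds for every width.

\begin{theorem}\label{th-ap}
Let $b\geq0$ be an almost periodic function on $\R^{m}$ which is not identically zero. Assume that one of the functions $a^0$, $a^1$ is at least $b$ outside a bounded set. Then \eqref{schro} is exponentially stable.
\end{theorem}

A constant $b$ gives back the theorem of \cite{Royer}. But it is also enough to damp one arbitrarily small ball, on one side, repeated along an arbitrary lattice. Rays which bounce between the two sides can then avoid the damping forever. When $a^0$ and $a^1$ are themselves almost periodic, stability holds if and only if $a\neq0$.

Our second main result needs no periodicity of any kind.

\begin{theorem}\label{th-thin}
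For every $\kappa\geq1$ there is $c=c(d,\kappa)>0$ with the following property. Let $r>0$ and $c_0>0$. Assume that each point of $\R^m$ is within distance $\kappa r$ of the center of a ball of radius $r$ on which $a^0\geq c_0$, or on which $a^1\geq c_0$. If $l\leq cr$, then \eqref{schro} is exponentially stable.
\end{theorem}

The patches may be placed arbitrarily, on either side, and since $\kappa$ is arbitrary their density may be as small as we like. This statement also contains the theorem of \cite{Royer}, by taking $r$ large. It leads to a characterization.

\begin{corollary}\label{cor-thick}
Let $a^0,a^1\geq0$ be bounded and uniformly continuous on $\R^m$. The following are equivalent:
\begin{enumerate}
\item[(i)] $a^0+a^1$ is thick;
\item[(ii)] \eqref{schro} is exponentially stable for some $l>0$;
\item[(iii)] \eqref{schro} is exponentially stable for all sufficiently small $l>0$.
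\end{enumerate}
\end{corollary}

As in \cite{Royer}, the decay is deduced from a resolvent estimate for the operator $H_a$ associated with \eqref{schro}, which is defined in Section \ref{sec-op}.

\begin{theorem}\label{th-res}
Under the assumptions of Theorem \ref{th-ap} or of Theorem \ref{th-thin}, there is $\tilde\gamma>0$ such that $(H_a-z)^{-1}$ exists and is uniformly bounded on $L^2(\Omega)$ for $\operatorname{Im}z\geq-\tilde\gamma$.
\end{theorem}

The tool behind Theorem \ref{th-thin} is an estimate for the free equation, which has a consequence of independent interest. We say that a measurable set $E\subset\R^m$ is \emph{$(r,L)$-dense} if each point of $\R^m$ is within distance $L$ of the center of a ball of radius $r$ contained in $E$.

\begin{theorem}\label{th-free}
Let $m\geq1$ and $T,r,L>0$. There are $N\geq1$ and $C\geq0$ such that, if $t_1<\dots<t_N$ are points of $[0,T]$ with step $T/N$ and $E_1,\dots,E_N$ are $(r,L)$-dense, then
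\[
\forall f\in L^2(\R^m),\qquad \nr f^2\leq C\sum_{j=1}^N\nr{e^{it_j\Delta}f}_{L^2(E_j)}^2 .
\]
In particular, if $b\geq0$ is bounded, uniformly continuous and thick, then for every $T>0$ there is $C\geq 0$ such that $\nr f^2\leq C\int_0^T\int_{\R^m}b\,|e^{it\Delta}f|^2\,dx\,dt$ for all $f\in L^2(\R^m)$.
\end{theorem}

This answers the question of Green and Kleinhenz positively, in every dimension and in arbitrarily small time.

\medskip

Let us say what is not proved here. We expect that in Corollary \ref{cor-thick} thickness implies stability for \emph{every} $l$. We obtain this for almost periodic indices and for thin guides, but a wide guide with small, irregularly placed patches remains open. The restriction comes from the fact that the proof of Theorem \ref{th-thin} samples the solution at multiples of $l^2/2\pi$, and needs this step to be small. We also do not treat thick indices which are merely measurable. Even for the free equation this case is a conjecture (see \cite{WX}). Finally, our constants come from compactness arguments and are not explicit.

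\medskip

In Section \ref{sec-op} we reduce Theorem \ref{th-res} to an inequality for boundary values of Neumann wave packets. This is a version of the criterion of \cite{RTTT,Miller}. Section \ref{sec-free} is devoted to the free equation. There we use Galilean invariance and the holomorphic extension in time, two ingredients which also appear in the work of Burq and Zhu on tori \cite{BZ}, together with a weak limit argument in the manner of Beurling (see \cite{GOR}). Thin guides are treated in Section \ref{sec-thin}. Section \ref{sec-sparse} contains a uniqueness theorem for multiple Fourier series whose spectrum is sparse along lines. It is applied to almost periodic indices in Section \ref{sec-ap}, by means of a sieve. The idea that arithmetic makes the boundary frequencies sparse comes from \cite{RTTT,TT}, and for $d=2$ and $b$ periodic Theorem \ref{th-ap} is close to \cite{TT}. We conclude in Section \ref{sec-time}.

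Points of $\Omega$ are written $(x,y)$ with $x\in\R^m$. A hat denotes the unitary Fourier transform in $x$, and $e^{it\Delta}$ always acts on $\R^m$. Unlabelled norms are $L^2$ norms, and $0\in\N$. Inequalities between measurable functions and inclusions in measurable sets are understood up to null sets.

\section{The dissipative operator and the transverse modes}\label{sec-op}

On $H^1(\Omega)$ we consider the form
\[
q_a(\f,\psi)=\int_\Omega\nabla\f\cdot\nabla\bar\psi-i\int_{\partial\Omega}a\f\bar\psi .
\]
By the trace inequality it is closed and sectorial. We let $H_a$ be the associated operator \cite[Theorem VI.2.1]{Kato}. It is dissipative and its resolvent set contains $\{\operatorname{Re}z<0\}$, so it is maximal dissipative. The solution of \eqref{schro} is $u(t)=e^{-itH_a}u_0$. For Lipschitz $a$ this is the operator of \cite[Section 2]{Royer}.

Set $\omega=\pi/l$, $e_0=l^{-1/2}$ and $e_n(y)=(2/l)^{1/2}\cos(n\omega y)$ for $n\geq1$. We expand $\f\in L^2(\Omega)$ as $\sum_n\f_n\otimes e_n$. If $\f\in H^1(\Omega)$ the series converges in $H^1(\Omega)$, so the traces at $y=0$ and $y=l$ are
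\[
\f^0=\sum_n e_n(0)\f_n,\qquad \f^1=\sum_n(-1)^ne_n(0)\f_n .
\]
For $\lambda\in\R$ and $0<\e<\omega^2/2$ we introduce the disjoint sets
\[
\Sigma^n_{\lambda,\e}=\big\{\xi\in\R^m:\ \big||\xi|^2+n^2\omega^2-\lambda\big|\leq\e\big\},\qquad n\in\N,
\]
and their union $\Sigma_{\lambda,\e}$. Let $\mathcal H_{\lambda,\e}$ be the space of $\f\in L^2(\Omega)$ such that each $\hat\f_n$ vanishes outside $\Sigma^n_{\lambda,\e}$. It is a spectral subspace of the Neumann Laplacian. For $\f\in\mathcal H_{\lambda,\e}$ the $\f_n$ are mutually orthogonal, and hence
\begin{equation}\label{trace}
\nr{\f^0}^2=\nr{\f^1}^2\geq l^{-1}\nr\f^2 .
\end{equation}

\begin{proposition}\label{prop-reduction}
Assume that there are $\e\in\left]0,\omega^2/2\right[$ and $C\geq0$ such that
\begin{equation}\label{packet}
\forall\lambda\in\R,\ \forall\f\in\mathcal H_{\lambda,\e},\qquad \nr\f^2\leq C\int_{\partial\Omega}a|\f|^2 .
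\end{equation}
Then the conclusion of Theorem \ref{th-res} holds.
\end{proposition}

\begin{proof}
\stepp Let $\lambda\in\R$ and $\f\in\mathcal D(H_a)$. Set $F=(H_a-\lambda)\f$, $h^\sigma=a^\sigma\f^\sigma$ for $\sigma\in\{0,1\}$, and $A^2=\int_{\partial\Omega}a|\f|^2$. Below, implicit constants do not depend on $\lambda$ or $\f$. We have $\nr{h^\sigma}\lesssim A$, and the imaginary part of $q_a(\f,\f)$ gives $A^2\leq\nr F\nr\f$. Testing the equation against functions $\chi\otimes e_n$ we find
\begin{equation}\label{modes}
\big(|\xi|^2+n^2\omega^2-\lambda\big)\hat\f_n=\hat F_n+ie_n(0)\hat h^0+ie_n(l)\hat h^1 .
\end{equation}

\stepp Write $\f=\f'+\f''$, where $\f'$ is the orthogonal projection of $\f$ on $\mathcal H_{\lambda,\e}$. Both terms belong to $H^1(\Omega)$. Let $\tau=(\lambda-|\xi|^2)/\omega^2$ and $\tau_+=\max(\tau,0)$. Since $|n^2-\tau|\geq(n-\sqrt{\tau_+})^2$, for $\xi\notin\Sigma^n_{\lambda,\e}$ we have
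\[
\big||\xi|^2+n^2\omega^2-\lambda\big|^{-1}\lesssim\big(1+(n-\sqrt{\tau_+})^2\big)^{-1}.
\]
The sum over $n$ of the right-hand side is bounded uniformly in $\tau$. Thus \eqref{modes} gives, almost everywhere,
\[
\sum_n|\hat\f''_n|\lesssim\Big(\sum_n|\hat F_n|^2\Big)^{1/2}+|\hat h^0|+|\hat h^1| ,
\]
so $\nr{\f''}_{L^2(\Omega)}+\nr{\f''}_{L^2(\partial\Omega)}\lesssim\nr F+A$. By \eqref{packet} we also have $\nr{\f'}\lesssim A+\nr{\f''}_{L^2(\partial\Omega)}$. Therefore $\nr\f\lesssim\nr F+\nr F^{1/2}\nr\f^{1/2}$, and $\nr\f\leq C_1\nr{(H_a-\lambda)\f}$ for some constant $C_1>0$.

\stepp Let $\tilde\gamma=1/(2C_1)$. Then $\nr\f\leq2C_1\nr{(H_a-z)\f}$ for $|\operatorname{Im}z|\leq\tilde\gamma$. The same holds for $\operatorname{Im}z\geq\tilde\gamma$ by dissipativity. The resolvent set of $H_a$ is thus open, closed and non-empty in the half-plane $\{\operatorname{Im}z\geq-\tilde\gamma\}$, and the result follows.
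\end{proof}

\section{The free Schr\"odinger equation}\label{sec-free}

We begin with a qualitative statement.

\begin{lemma}\label{lem-uc}
Let $v\in\mathcal S'(\R^m)$ and let $B$ be an open ball. Assume that for each $\phi\in C_0^\infty(B)$ the function $t\mapsto\innp{e^{it\Delta}v}\phi$ vanishes on a set of positive measure. Then $v=0$.
\end{lemma}

\begin{proof}
For $\operatorname{Im}z\leq0$ let $e^{iz\Delta}$ be the Fourier multiplier by $e^{-iz|\xi|^2}$, and set $h(z)=\innp{e^{iz\Delta}v}\phi$. This function is continuous on the closed lower half-plane and holomorphic in its interior. For some $k$, the function $(z-i)^{-k}h(z)$ is bounded there. By the theorem of F.~and M.~Riesz \cite{Koosis}, a bounded holomorphic function on a half-plane whose boundary values vanish on a set of positive measure is zero. So $h=0$. Taking $z=-i$, we see that $e^\Delta v$ vanishes on $B$. As $e^{\Delta}v$ is real analytic, it vanishes everywhere, and $\hat v=0$.
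\end{proof}

We fix $g\in\mathcal S(\R^m)$ with $\nr g=1$ and set $K=(|x|^2-\Delta)^{-m}$. This operator is self-adjoint and Hilbert--Schmidt on $L^2(\R^m)$, and $K^{-1}$ is continuous on $\mathcal S(\R^m)$. The next estimate is local in phase space, which is why compactness is available.

\begin{proposition}\label{prop-local}
Let $T,r,L,\beta>0$. There are $N_0\geq1$ and $C_0\geq0$ with the following property. Let $N\geq N_0$, and let $t_1,\dots,t_N\in[0,T]$ be at mutual distances at least $T/(8N)$. Let $F_1,\dots,F_N$ be measurable sets, each containing a ball of radius $r$ centered in $\bar B(0,L)$. Then for all $v\in L^2(\R^m)$
\[
|\innp vg|^2\leq\frac{C_0}N\sum_{j=1}^N\nr{K\mathbf 1_{F_j}e^{it_j\Delta}v}^2+\beta\nr{Kv}^2 .
\]
\end{proposition}

\begin{proof}
\stepp Otherwise there are $N_k\to\infty$, times $t_{k,j}$ and sets $F_{k,j}$ as in the statement, and $v_k\in L^2(\R^m)$, such that
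\[
\innp{v_k}g=1,\qquad\nr{Kv_k}^2\leq\beta^{-1},\qquad \frac1{N_k}\sum_j\nr{K\mathbf 1_{F_{k,j}}e^{it_{k,j}\Delta}v_k}^2\longrightarrow0 .
\]
We extract subsequences without further notice. The sequence $Kv_k$ has a weak limit $w$ in $L^2$. Let $v=K^{-1}w\in\mathcal S'$. Then $\innp{v_k}\phi=\innp{Kv_k}{K^{-1}\phi}$ tends to $\innp v\phi$, uniformly for $\phi$ in compact subsets of $\mathcal S$. In particular $\innp vg=1$.

\stepp Cover $\bar B(0,L)$ by $M$ open balls of radius $r/2$. Each $F_{k,j}$ contains one of them. Hence one of these balls, say $B$, is contained in $F_{k,j}$ for all $j$ in a set $I_k$ of at least $N_k/M$ indices. The measures
\[
\mu_k=\frac1{N_k}\sum_{j\in I_k}\delta_{t_{k,j}}
\]
converge weakly to a measure $\mu$ on $[0,T]$ of mass at least $1/M$. By the separation of the times, $\mu\leq 8T^{-1}dt$. So the support of $\mu$ has positive Lebesgue measure.

\stepp Let $\phi\in C_0^\infty(B)$. The functions $h_k(t)=\innp{e^{it\Delta}v_k}\phi$ converge uniformly on $[0,T]$ to $h(t)=\innp{e^{it\Delta}v}\phi$. For $j\in I_k$ we have
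\[
|h_k(t_{k,j})|\leq\nr{K\mathbf 1_{F_{k,j}}e^{it_{k,j}\Delta}v_k}\nr{K^{-1}\phi}.
\]
Thus $\int|h|^2d\mu=\lim\int|h_k|^2d\mu_k=0$, and $h$ vanishes on the support of $\mu$. Lemma \ref{lem-uc} gives $v=0$, which contradicts $\innp vg=1$.
\end{proof}

We now move this estimate over the whole phase space. For $Z=(X,\Xi)\in\R^{2m}$ we set $W_Zf(x)=e^{-i\Xi\cdot x}f(x+X)$ and $dZ=(2\pi)^{-m}dX\,d\Xi$. By Plancherel's formula,
\begin{equation}\label{moyal}
\int|\innp{W_Zf}g|^2\,dZ=\nr f^2,\qquad\int\nr{KW_Zf}^2dZ=\nr K_{\HS}^2\nr f^2 .
\end{equation}
The second identity follows from the first, applied to an orthonormal basis of eigenfunctions of $K$. Let $Z(t)=(X+2t\Xi,\Xi)$. By Galilean invariance, $e^{it\Delta}W_Z$ and $W_{Z(t)}e^{it\Delta}$ differ by a constant of modulus one. Consequently, for a measurable set $E$,
\[
\mathcal O(t,E,f;Z):=\nr{K\mathbf 1_{E-X-2t\Xi}\,e^{it\Delta}W_Zf}^2=\nr{KW_{Z(t)}\mathbf 1_Ee^{it\Delta}f}^2 .
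\]
Since $Z\mapsto Z(t)$ preserves the measure, we get
\begin{equation}\label{obs}
\int\mathcal O(t,E,f;Z)\,dZ=\nr K_{\HS}^2\nr{e^{it\Delta}f}_{L^2(E)}^2 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{th-free}]
We use Proposition \ref{prop-local} with $\beta=(2\nr K_{\HS}^2)^{-1}$ and $N=N_0$. Every translate of $E_j$ contains a ball of radius $r$ centered in $\bar B(0,L)$. So for all $Z$
\[
|\innp{W_Zf}g|^2\leq\frac{C_0}N\sum_j\mathcal O(t_j,E_j,f;Z)+\beta\nr{KW_Zf}^2 .
\]
We integrate in $Z$, use \eqref{moyal} and \eqref{obs}, and absorb the last term. This gives the first statement.

If $b$ is thick, there are $L,c_0>0$ such that each ball of radius $L$ contains a point where $b\geq2c_0$. If $b$ is also uniformly continuous, then $E=\{b\geq c_0\}$ is $(r,L)$-dense for some $r>0$. We take $E_j=E$ and average over $t_1\in[0,T/N]$.
\end{proof}

\section{Arbitrary patches on a thin waveguide}\label{sec-thin}

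\begin{proposition}\label{prop-thin}
For a suitable $c=c(d,\kappa)$, the assumptions of Theorem \ref{th-thin} imply \eqref{packet}.
\end{proposition}

\begin{proof}
\stepp After a dilation we may assume that $r=1$. Let $E^\sigma=\{a^\sigma\geq c_0\}$ for $\sigma\in\{0,1\}$. Let $N_0$ and $C_0$ be given by Proposition \ref{prop-local} with $T=r=1$, $L=\kappa$ and $\beta=(16\nr K_{\HS}^2)^{-1}$. We set
\[
c=\Big(\frac\pi{2N_0}\Big)^{1/2},\qquad s=\frac\pi{2\omega^2}=\frac{l^2}{2\pi},\qquad N=\Big\lfloor\frac1{4s}\Big\rfloor .
\]
If $l\leq c$, then $N\geq N_0$ and $s\geq1/(8N)$. The times $js$, $0\leq j<4N$, lie in $[0,1]$.

\stepp Let $\f\in\mathcal H_{\lambda,\e}$. Let $f^+$ and $f^-$ be the sums of $e_n(0)\f_n$ over even and odd $n$ respectively. For $p\in\Z/4\Z$ we put $f_p=f^++i^pf^-$. Then $f_0=\f^0$, $f_2=\f^1$, and $\nr{f_p}^2=\nr{f^+}^2+\nr{f^-}^2$ for all $p$.

On $\Sigma^n_{\lambda,\e}$ and for $0\leq j<4N$ we have $|e^{-ijs|\xi|^2}-e^{-ijs\lambda}i^{jn^2}|\leq\e$. Moreover $n^2$ is congruent to $0$ or $1$ modulo $4$ according as $n$ is even or odd. Hence
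\begin{equation}\label{revival}
\nr{e^{ijs\Delta}f_p-e^{-ijs\lambda}f_{p+j}}\leq\e\nr{f_0}.
\end{equation}

\stepp Fix $Z=(X,\Xi)$. For each $j$ there is $\sigma_j\in\{0,1\}$ such that $E^{\sigma_j}-X-2js\Xi$ contains a unit ball centered in $\bar B(0,\kappa)$. Among the $2N$ even indices $j$, at least $N$ give the same value $p\in\{0,2\}$ to $2\sigma_j-j$ modulo $4$. Among the odd ones, at least $N$ give the same value $p'\in\{1,3\}$. We apply Proposition \ref{prop-local} to $W_Zf_p$ with $N$ of the former times, and to $W_Zf_{p'}$ with $N$ of the latter. Since $|i^p+i^{p'}|=\sqrt2$, any complex numbers $\zeta^\pm$ satisfy
\[
|\zeta^++i^p\zeta^-|^2+|\zeta^++i^{p'}\zeta^-|^2\geq\tfrac12\big(|\zeta^+|^2+|\zeta^-|^2\big).
\]
We obtain an inequality which no longer involves our choices:
\[
\frac12\sum_\pm|\innp{W_Zf^\pm}g|^2\leq\frac{C_0}N\sum_{j=0}^{4N-1}\sum_{\sigma=0}^1\mathcal O(js,E^\sigma,f_{2\sigma-j};Z)+\beta\sum_{p=0}^3\nr{KW_Zf_p}^2 .
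\]

\stepp We integrate in $Z$. By \eqref{moyal}, \eqref{obs} and then \eqref{revival},
\begin{align*}
\frac14\nr{f_0}^2&\leq\frac{C_0\nr K_{\HS}^2}N\sum_{j,\sigma}\nr{e^{ijs\Delta}f_{2\sigma-j}}_{L^2(E^\sigma)}^2\\
&\leq8C_0\nr K_{\HS}^2\Big(\nr{\f^0}_{L^2(E^0)}^2+\nr{\f^1}_{L^2(E^1)}^2+2\e^2\nr{f_0}^2\Big).
\end{align*}
For $\e$ small enough, independently of $\lambda$, the last term is absorbed. With \eqref{trace} this proves \eqref{packet}.
\end{proof}

\section{Fourier series with sparse spectrum}\label{sec-sparse}

Let $k\geq1$. We say that $J\subset\Z^k$ is \emph{$(H,\rho)$-sparse} if there is an integer $q\geq1$ such that $J+q\Z^k=J$ and
\begin{equation}\label{sparse}
\#\{0\leq n<q:\ j+nv\in J\}\leq\rho q\qquad\text{for all } j,v\in\Z^k\text{ with }0<|v|\leq H .
\end{equation}
A bounded sequence $c$ on $\Z^k$ \emph{has gap $r$} if the distribution $\check c(\theta)=\sum_jc_je^{-ij\cdot\theta}$ on $\R^k$ vanishes on $B(0,r)$.

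\begin{proposition}\label{prop-gap}
For every $\delta>0$ there are $H\geq1$ and $\rho>0$ such that any bounded sequence on $\Z^k$ with gap $\delta$ and support in an $(H,\rho)$-sparse set is zero.
\end{proposition}

For $k=1$ this follows from classical density theorems. For $k\geq2$ small density alone is not enough, as the spectrum of $\sum_ne^{in\theta_1}$ shows. We will thin out the support until it is separated modulo a subspace, and then use the Ingham--Kahane argument \cite{Kahane}. Producing a subgroup from the translates of an auxiliary polynomial is an idea familiar from zero estimates \cite{Philippon}.

\begin{proof}
\stepp \emph{Multipliers.} A multiplier of size $r'$ is a function $P(j)=\int e^{ij\cdot\theta}d\mu(\theta)$, where $\mu$ is a finite complex measure supported in $\bar B(0,r')$. Its translates are multipliers of the same size. If $c$ has gap $r>r'$, then $Pc$ has gap $r-r'$, because $(Pc)^\vee=\mu*\check c$.

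Let $\eta=\delta/(2k+1)$. Take $\chi\in C_0^\infty(B(0,\eta))$ with integral $1$, and let $R(y)=\int e^{iy\cdot\theta}\chi(\theta)\,d\theta$. Choose $H_0\geq1$ so large that
\[
\sum_{y\in Y\setminus\{y'\}}|R(y-y')|\leq\tfrac12
\]
for every $H_0$-separated set $Y\subset\R^k$ and every $y'\in Y$. Then the matrix $(R(y-y'))_{y,y'\in Y}$ is invertible on $\ell^1(Y)$. So, for each $y_0\in Y$, an $\ell^1$ combination of translates of $R$ is a multiplier of size $\eta$ which equals $1$ at $y_0$ and $0$ on the rest of $Y$.

\stepp \emph{Constants.} Set $H_i=(k+1)^iH_0$ and $H=H_k$. Call $v\in\Z^k$ \emph{short} if $|v|\leq H$. Let $\mathcal W$ be the finite set of subgroups of $\Z^k$ generated by short vectors; it contains $\{0\}$ and $\Z^k$. For $W\in\mathcal W$ let $\overline W=\Z^k\cap\Span W$, and fix a basis of this lattice. We choose
\begin{itemize}
\item[--] an integer $N\geq1$ such that $N\overline W\subset W$ for all $W\in\mathcal W$;
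\item[--] a bound $\Lambda$, valid for all $W$, on the sum of the lengths of the vectors of the dual basis in $\Span W$;
\item[--] $\tau\in\left]0,1/N\right[$ such that $2\pi\Lambda\tau\leq\eta/M$, where $M$ is the number of pairs $(W,v)$ with $W\in\mathcal W$ and $v$ short.
\end{itemize}
Finally let $\rho=\tau^k$, and let $J$ be $(H,\rho)$-sparse with period $q$. We prove the following claim.

\smallskip
\emph{Let $c\neq0$ have gap $r>2\eta$ and be supported in $J\cap(j_0+\Gamma)$, where $\Gamma=\overline{W_0}\neq\{0\}$ for some $W_0\in\mathcal W$. Then there is a non-zero bounded sequence with gap $r-2\eta$, supported in a set of the same form with a lattice of smaller rank (possibly zero).}
\smallskip

Starting from $\Gamma=\Z^k$, at most $k$ applications of the claim turn a counterexample to the proposition into a non-zero sequence with gap $\eta$ supported at one point. This is impossible.

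\stepp \emph{An auxiliary function.} Let $k'$ be the rank of $\Gamma$ and $e_1^*,\dots,e_{k'}^*$ its dual basis. The lattice $\Gamma$ contains a non-zero short vector $v$. Averaging \eqref{sparse} over $j\in(j_0+\Gamma)/q\Gamma$, we see that $J\cap(j_0+\Gamma)$ consists of at most $\rho q^{k'}$ classes modulo $q\Gamma$. On the other hand there are more than $(\tau q)^{k'}\geq\rho q^{k'}$ characters
\[
j\mapsto\exp\Big(\frac{2\pi i}q\,(n_1e_1^*+\dots+n_{k'}e_{k'}^*)\cdot j\Big),\qquad n_1,\dots,n_{k'}\in\Z\cap[0,\tau q],
\]
and they are $q\Gamma$-periodic. So a non-trivial linear combination $P$ of them vanishes on $J\cap(j_0+\Gamma)$. It is a multiplier of size $\eta/M$. As $N\tau<1$, these characters remain distinct on $N\Gamma$. Therefore $P$ does not vanish identically on any coset of $N\Gamma$.

\stepp \emph{Thinning the support.} Let $X$ be the support of $c$. Consider the pairs $(W,v)$ with $W\in\mathcal W$, $W\subset\Gamma$ and $v\in\Gamma$ short. We call such a pair \emph{bad} if
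\[
P\equiv0\text{ on }X+W,\qquad P\not\equiv0\text{ on }X+W+\Z v,\qquad (X-X)\cap(v+W)\neq\emptyset .
\]
Suppose that $(W,v)$ is bad. By periodicity there are $n\geq0$ and $w\in W$ such that $P\equiv0$ on $X+W+nv$, while $P'=P(\cdot+w+(n+1)v)$ is not identically zero on $X$. We replace $c$ by $P'c\neq0$, whose support is $X'\subset X$. If $x\in X$ and $x+v\in X+W$, then $P'(x)=0$. Thus $(X'-X')\cap(v+W)=\emptyset$, and $(W,v)$ will never be bad again.

After at most $M$ such steps we have a non-zero sequence with gap $r-\eta$ and no bad pair. We still denote it by $c$, and its support by $X$.

Choose $W\in\mathcal W$, $W\subset\Gamma$, maximal such that $P\equiv0$ on $X+W$. This is possible since $\{0\}$ has this property. The rank of $W$ is less than $k'$, since otherwise $W\supset N\Gamma$. By maximality and the absence of bad pairs,
\begin{equation}\label{nodiff}
v\in\Gamma\text{ short and }v\in X-X+W\quad\Longrightarrow\quad v\in W .
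\end{equation}

\stepp \emph{Isolating a coset.} For $0\leq i\leq k$ let $V_i$ be the span of $\{w\in W:|w|\leq H_i\}$. These spaces increase and have dimension at most $k-1$, so $V_i=V_{i+1}$ for some $i<k$. Let $\Pi$ be the orthogonal projection on $V_i^\perp$.

Let $x,x'\in X$ with $|\Pi(x-x')|\leq H_0$. Every point of $V_i$ is within distance $kH_i$ of $W\cap V_i$. So there is $w\in W\cap V_i$ such that $v=x-x'-w$ satisfies $|v|\leq H_0+kH_i\leq H_{i+1}$. By \eqref{nodiff}, $v\in W$. Then $v\in V_{i+1}=V_i$, and $\Pi x=\Pi x'$.

This shows that $\Pi X$ is $H_0$-separated. Pick $x_0\in X$. Composing with $\Pi$ the multiplier of the first step, we get a multiplier of size $\eta$ which equals $1$ at $x_0$ and vanishes on $X\setminus(x_0+V_i)$. Its product with $c$ is non-zero, has gap $r-2\eta$, and is supported in $J\cap(x_0+\Z^k\cap V_i)$. As $V_i$ is spanned by short vectors, the claim is proved.
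\end{proof}

We will use the dual statement.

\begin{corollary}\label{cor-interp}
For every $\delta>0$ there are $H\geq1$ and $\rho>0$ with the following property. If $J\ni0$ is $(H,\rho)$-sparse, there is a smooth function $\psi(\theta)=\sum_j\psi_je^{-ij\cdot\theta}$, vanishing outside $B(0,2\delta)+2\pi\Z^k$, such that $\psi_0=1$ and $\psi_j=0$ for all $j\in J\setminus\{0\}$.
\end{corollary}

\begin{proof}
Take $H$ and $\rho$ from Proposition \ref{prop-gap}, and decrease $\rho$ so that $2\pi\sqrt k\,\rho\leq\delta$. Let $q$ be as in \eqref{sparse}. Since $0\in J$, we have $q\geq1/\rho$.

If $c$ is $q\Z^k$-periodic, then $\check c$ is a measure on the grid $G=(2\pi/q)\Z^k$, whose mass at $\theta$ is proportional to $\sum_{j\bmod q}c_je^{-ij\cdot\theta}$. By Proposition \ref{prop-gap} and finite-dimensional duality, the characters $j\mapsto e^{ij\cdot\theta}$ with $\theta\in G\cap B(0,\delta)$ span all functions on $J/q\Z^k$. So a linear combination $P$ of them equals $1$ on $q\Z^k$ and $0$ on the rest of $J$.

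Let $\phi$ be the convolution of the normalized indicator function of $[-\pi/q,\pi/q]^k$ with a smooth function of integral $1$ supported in $B(0,\delta/2)$. It is supported in $B(0,\delta)$. The numbers $\phi_j=\int e^{ij\cdot\theta}\phi(\theta)\,d\theta$ satisfy $\phi_0=1$ and $\phi_j=0$ for $j\in q\Z^k\setminus\{0\}$. It remains to take $\psi_j=P(j)\phi_j$.
\end{proof}

\section{Almost periodic absorption index}\label{sec-ap}

Let $b$ be as in Theorem \ref{th-ap}. After a translation we may assume that $b(0)>0$. We approximate $b$ uniformly, within $b(0)/4$, by a finite sum of exponentials. The frequencies of this sum lie in a group $\Z\alpha_1+\dots+\Z\alpha_k$, where $k\geq1$ and $\alpha_1,\dots,\alpha_k\in\R^m$ are linearly independent over $\Z$. We set
\[
\alpha(j)=j_1\alpha_1+\dots+j_k\alpha_k\quad(j\in\Z^k),\qquad\Phi(x)=(\alpha_1\cdot x,\dots,\alpha_k\cdot x).
\]
The approximating sum is a continuous $2\pi\Z^k$-periodic function of $\Phi(x)$. So there is $\delta>0$ such that
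\begin{equation}\label{bohr}
b(x)\geq b(0)/4\qquad\text{whenever }\Phi(x)\in B(0,2\delta)+2\pi\Z^k .
\end{equation}

For $\xi\in\Sigma_{\lambda,\e}$ we consider the set
\[
J(\xi,\lambda,\e)=\{j\in\Z^k:\ \xi+\alpha(j)\in\Sigma_{\lambda,\e}\},
\]
which contains $0$. We identify subsets of $\Z^k$ with points of the compact metrizable space $\{0,1\}^{\Z^k}$. Let $\mathcal J_\e$ be the closure of the family of all $J(\xi,\lambda,\e')$ with $\e'\leq\e$, $\lambda\in\R$ and $\xi\in\Sigma_{\lambda,\e'}$. Let $\mathcal J_0=\bigcap_{\e>0}\mathcal J_\e$.

\begin{lemma}\label{lem-sieve}
For all $H\geq1$ and $\rho>0$, each $J\in\mathcal J_0$ is contained in an $(H,\rho)$-sparse set.
\end{lemma}

\begin{proof}
\stepp Let $Q(j)=|\alpha(j)|^2/\omega^2$. This quadratic form is positive on $\Z^k\setminus\{0\}$. The set $J$ is the limit of a sequence $J(\xi_s,\lambda_s,\e_s)$ with $\e_s\to0$. For $j\in J$ and $s$ large there is therefore a perfect square $r_s(j)$ such that
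\begin{equation}\label{squares}
r_s(j)=A_s(j)-Q(j)+o(1)\qquad(s\to\infty),
\end{equation}
where $A_s(j)=\omega^{-2}\big(\lambda_s-|\xi_s|^2-2\xi_s\cdot\alpha(j)\big)$ is an affine function of $j$.

Let $j^{(0)}=0$, and let $j^{(1)},\dots,j^{(h)}\in J$ be a basis of the span of $J$. There are an integer $N\geq1$ and affine functions $n_0,\dots,n_h:\Z^k\to\Z$ such that $\sum_in_i(j)=N$ and $\sum_in_i(j)j^{(i)}=Nj$ for all $j\in J$. We use them to eliminate $A_s$ from \eqref{squares}. For $j\in J$ we obtain
\begin{equation}\label{exact}
Nr_s(j)-\sum_in_i(j)r_s(j^{(i)})=\sum_in_i(j)Q(j^{(i)})-NQ(j)
\end{equation}
up to $o(1)$. The left-hand side is an integer and the right-hand side does not depend on $s$. So \eqref{exact} holds exactly for $s$ large enough (depending on $j$).

\stepp Let $1,\vartheta_1,\dots,\vartheta_t$ be a basis of the $\Q$-vector space spanned by $1$ and the coefficients of $Q$. Let $\varpi$ be the $\Q$-linear map which fixes $1$ and sends each $\vartheta_i$ to a nearby rational number. Then $\tilde Q=\varpi\circ Q$ is a quadratic form with rational coefficients. If the approximations are good enough, $\tilde Q(v)>0$ for $0<|v|\leq H$. Applying $\varpi$ to \eqref{exact}, we may replace $Q$ by $\tilde Q$ there.

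Let $D$ be a positive common multiple of $8$, of $N$, of the denominators of the coefficients of $\tilde Q$, and of the numerators of the $\tilde Q(v)$ for $0<|v|\leq H$. By Dirichlet's theorem there are infinitely many primes $p\equiv-1\pmod D$. For such a prime, $-1$ is not a square modulo $p$, while by quadratic reciprocity every prime divisor of $D$ is a non-zero square. Hence
\begin{equation}\label{nonres}
-\tilde Q(v)\text{ is not a square in }\mathbb F_p\qquad(0<|v|\leq H).
\end{equation}
Let $q$ be the product of $\ell$ distinct such primes, with $(5/7)^\ell\leq\rho$. After extraction, the residues of the $r_s(j^{(i)})$ modulo $q$ do not depend on $s$. Then, for each prime $p\mid q$, \eqref{exact} provides an affine function $A^{(p)}:\Z^k\to\mathbb F_p$ such that $r_s(j)\equiv A^{(p)}(j)-\tilde Q(j)\pmod p$ for $j\in J$ and $s$ large. So $J$ is contained in the $q\Z^k$-periodic set
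\[
\tilde J=\big\{j\in\Z^k:\ A^{(p)}(j)-\tilde Q(j)\text{ is a square in }\mathbb F_p\text{ for all primes }p\mid q\big\},
\]
where $0$ counts as a square.

\stepp Let $j\in\Z^k$ and $0<|v|\leq H$. Modulo $p$, the value of $A^{(p)}-\tilde Q$ at $j+nv$ can be written $e-\tilde Q(v)(n-n')^2$ for some $e,n'\in\mathbb F_p$. By \eqref{nonres}, $y^2+\tilde Q(v)(n-n')^2$ is the norm form of $\mathbb F_{p^2}$ in the variables $y$ and $n-n'$. It takes the value $e$ at no more than $p+1$ points $(y,n)\in\mathbb F_p^2$. At most two values of $n$ give $y=0$. So the number of admissible $n\in\mathbb F_p$ is at most $(p+3)/2\leq5p/7$, since $p\geq7$. By the Chinese remainder theorem, $\tilde J$ satisfies \eqref{sparse}.
\end{proof}

\begin{proposition}\label{prop-ap}
There are $\e>0$ and $C\geq0$ such that $\nr f^2\leq C\int_{\R^m}b|f|^2$ for all $\lambda\in\R$ and all $f\in L^2(\R^m)$ with $\hat f=0$ outside $\Sigma_{\lambda,\e}$.
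\end{proposition}

\begin{proof}
\stepp Let $w_j$ be proportional to $(1+|j|)^{-k-1}$, with $\sum_{j\in\Z^k}w_j=\frac12$. Consider the smooth functions $\psi=\sum_j\psi_je^{-ij\cdot\theta}$ which vanish outside $B(0,2\delta)+2\pi\Z^k$ and satisfy $\psi_0=1$. To each of them we associate
\[
\mathcal U_\psi=\big\{J\subset\Z^k:\ |\psi_j|\leq w_j\text{ for all }j\in J\setminus\{0\}\big\}.
\]
This set is open, because $|\psi_j|\leq w_j$ for all but finitely many $j$. By Lemma \ref{lem-sieve} and Corollary \ref{cor-interp}, the sets $\mathcal U_\psi$ cover $\mathcal J_0$. By compactness, there are a finite family $\Psi$ and $\e>0$ such that $\mathcal J_\e\subset\bigcup_{\psi\in\Psi}\mathcal U_\psi$.

\stepp Let $f$ be as in the statement, and let $f_\psi=(\psi\circ\Phi)f$. For almost all $\xi$ we have
\[
\hat f_\psi(\xi)=\sum_j\psi_j\hat f(\xi+\alpha(j)).
\]
If $\xi\in\Sigma_{\lambda,\e}$, only the indices $j\in J(\xi,\lambda,\e)$ contribute, and this set belongs to $\mathcal U_\psi$ for some $\psi\in\Psi$. Therefore, almost everywhere,
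\[
|\hat f(\xi)|\leq\sum_{\psi\in\Psi}|\hat f_\psi(\xi)|+\sum_jw_j|\hat f(\xi+\alpha(j))| .
\]
Taking $L^2$ norms, we get $\frac12\nr f\leq\sum_{\psi\in\Psi}\nr{f_\psi}$. We conclude with \eqref{bohr}.
\end{proof}

The last ingredient is that bounded sets are negligible.

\begin{lemma}\label{lem-bounded}
Let $U\subset\R^m$ be bounded and measurable. If $\e$ is small and $\hat f=0$ outside $\Sigma_{\lambda,\e}$, then $\nr f_{L^2(U)}^2\lesssim\sqrt\e\nr f^2$, uniformly in $\lambda$.
\end{lemma}

\begin{proof}
On a line parallel to the first axis, $\Sigma_{\lambda,\e}$ is contained in a set of the form $\{t:t^2\in c+\omega^2\Z+[-\e,\e]\}$. The intersection of this set with $[R,R+2]$, $R\geq0$, consists of $O(1+R)$ intervals of length at most $\min(\sqrt{2\e},\e/R)$. So $|\Sigma_{\lambda,\e}\cap B(\xi,1)|\lesssim\sqrt\e$, uniformly in $\xi$ and $\lambda$.

Choose $\chi\in\mathcal S(\R^m)$ with $|\chi|\geq1$ on $U$ and $\hat\chi$ supported in $B(0,1)$. By the Cauchy--Schwarz inequality, $|\widehat{\chi f}(\xi)|^2\lesssim\sqrt\e\int_{B(\xi,1)}|\hat f|^2$. It remains to integrate in $\xi$.
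\end{proof}

\begin{proof}[Proof of Theorem \ref{th-res}]
By Proposition \ref{prop-reduction} it suffices to check \eqref{packet}. In the setting of Theorem \ref{th-thin} this is Proposition \ref{prop-thin}.

In the setting of Theorem \ref{th-ap}, let $a^\sigma\geq b$ outside a bounded set $U$. For $\f\in\mathcal H_{\lambda,\e}$, the Fourier transform of $\f^\sigma$ vanishes outside $\Sigma_{\lambda,\e}$. For all small $\e$, Proposition \ref{prop-ap} and Lemma \ref{lem-bounded} give
\[
\nr{\f^\sigma}^2\lesssim\int_{\R^m}a^\sigma|\f^\sigma|^2+\sqrt\e\nr{\f^\sigma}^2,
\]
with a constant independent of $\e$ and $\lambda$. We fix $\e$ small enough to absorb the last term, and use \eqref{trace}.
\end{proof}

\section{Time decay and necessity of thickness}\label{sec-time}

\begin{proof}[Proof of Theorems \ref{th-ap} and \ref{th-thin}]
By the Gearhart--Pr\"uss theorem \cite{Pruss}, a contraction semigroup on a Hilbert space decays exponentially if the resolvent of its generator exists and is uniformly bounded on the imaginary axis. For $e^{-itH_a}$ this is provided by Theorem \ref{th-res}.
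\end{proof}

The converse direction requires no regularity of $a$.

\begin{proposition}\label{prop-necessary}
If \eqref{schro} is exponentially stable, then $a^0+a^1$ is thick.
\end{proposition}

\begin{proof}
Stability implies that $H_a$, and hence $H_a^*$, has a bounded inverse. Fix $\chi\in C_0^\infty(B(0,1))$ with $\nr\chi^2=1/l$. For $x_0\in\R^m$ and $L>0$ let
\[
\f(x,y)=L^{-m/2}\chi\Big(\frac{x-x_0}L\Big),\qquad\psi=(H_a^*)^{-1}\f .
\]
Then $\nr\f=1$, $\nr\psi\lesssim1$ and $\nr{\nabla\psi}^2=\operatorname{Re}\innp\f\psi\lesssim1$. By the trace inequality,
\[
1=\innp\f{H_a^*\psi}=q_a(\f,\psi)\lesssim\nr{\nabla\f}+\nr{a\f}_{L^2(\partial\Omega)}\lesssim\frac1L+\Big(L^{-m}\int_{B(x_0,L)}(a^0+a^1)\Big)^{1/2},
\]
uniformly in $x_0$ and $L$. It is enough to fix $L$ large.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-thick}]
Clearly (iii) implies (ii), and (ii) implies (i) by Proposition \ref{prop-necessary}. Assume (i). There are $L,c_0>0$ such that each ball of radius $L$ contains a point where $a^0\geq2c_0$ or $a^1\geq2c_0$. By uniform continuity there is a fixed $r\in\left]0,L\right]$ such that the same function is at least $c_0$ on the ball of radius $r$ around that point. Theorem \ref{th-thin} with $\kappa=L/r$ gives (iii).
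\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} N. Anantharaman and F. Maci\`a, Semiclassical measures for the Schr\"odinger equation on the torus, \emph{J. Eur. Math. Soc.} 16 (2014).

\bibitem{ABR} R. Ayechi, I. Boukhris and J. Royer, Energy decay for a system of Schr\"odinger equations in a wave guide, arXiv:2111.05580.

\bibitem{BZ} N. Burq and H. Zhu, Observability of Schr\"odinger propagators on tori in rough settings, arXiv:2509.23965.

\bibitem{GK} W. Green and P. Kleinhenz, Observability of Schr\"odinger equations in Euclidean space, arXiv:2604.11695.

\bibitem{GOR} K. Gr\"ochenig, J. Ortega-Cerd\`a and J. L. Romero, Deformation of Gabor systems, \emph{Adv. Math.} 277 (2015).

\bibitem{HWW} S. Huang, G. Wang and M. Wang, Observable sets, potentials and Schr\"odinger equations, \emph{Comm. Math. Phys.} 395 (2022).

\bibitem{Jaffard} S. Jaffard, Contr\^ole interne exact des vibrations d'une plaque rectangulaire, \emph{Portugal. Math.} 47 (1990).

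\bibitem{Kahane} J.-P. Kahane, Pseudo-p\'eriodicit\'e et s\'eries de Fourier lacunaires, \emph{Ann. Sci. \'Ecole Norm. Sup.} 79 (1962).

\bibitem{Kato} T. Kato, \emph{Perturbation Theory for Linear Operators}, Springer, 1980.

\bibitem{Komornik} V. Komornik, On the exact internal controllability of a Petrowsky system, \emph{J. Math. Pures Appl.} 71 (1992).

\bibitem{Koosis} P. Koosis, \emph{Introduction to $H_p$ Spaces}, second edition, Cambridge University Press, 1998.

\bibitem{MPS} J. Martin and K. Pravda-Starov, Geometric conditions for the exact controllability of fractional free and harmonic Schr\"odinger equations, \emph{J. Evol. Equ.} 21 (2021).

\bibitem{Miller} L. Miller, Controllability cost of conservative systems: resolvent condition and transmutation, \emph{J. Funct. Anal.} 218 (2005).

\bibitem{Philippon} P. Philippon, Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs, \emph{Bull. Soc. Math. France} 114 (1986).

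\bibitem{Pruss} J. Pr\"uss, On the spectrum of $C_0$-semigroups, \emph{Trans. Amer. Math. Soc.} 284 (1984).

\bibitem{RTTT} K. Ramdani, T. Takahashi, G. Tenenbaum and M. Tucsnak, A spectral approach for the exact observability of infinite-dimensional systems with skew-adjoint generator, \emph{J. Funct. Anal.} 226 (2005).

\bibitem{Royer} J. Royer, Exponential decay for the Schr\"odinger equation on a dissipative waveguide, \emph{Ann. Henri Poincar\'e} 16 (2015), 1807--1836; arXiv:1403.0424.

\bibitem{Taufer} M. T\"aufer, Controllability of the Schr\"odinger equation on unbounded domains without geometric control condition, \emph{ESAIM Control Optim. Calc. Var.} 29 (2023).

\bibitem{TT} G. Tenenbaum and M. Tucsnak, Fast and strongly localized observation for the Schr\"odinger equation, \emph{Trans. Amer. Math. Soc.} 361 (2009).

\bibitem{WX} L. Wei and H. Xu, Uniform Hankel spectral inequalities and observability of Schr\"odinger equations with inverse-square potentials without geometric control, arXiv:2612.42495.

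\bibitem{Wunsch} J. Wunsch, Periodic damping gives polynomial energy decay, \emph{Math. Res. Lett.} 24 (2017).

\end{thebibliography}

\end{document}
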